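\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\CO}{\operatorname{CO}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Smoothness of subRiemannian conformal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Liouville theorem, conformal maps, quasiconformal maps, subRiemannian geometry}

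\begin{abstract}
We prove that metrically conformal homeomorphisms between subRiemannian manifolds of constant rank are smooth, with no assumption of equiregularity. We also prove that $1$-quasiconformal maps between equiregular manifolds are smooth, as conjectured by Capogna, Citti, Le Donne and Ottazzi. In contrast with the case of isometries, smoothness fails when the rank may vary.
\end{abstract}

\maketitle

\section{Introduction}

Two classical theorems recover the smoothness of a map between Riemannian manifolds from its effect on distances. One, due to Myers and Steenrod \cite{MS}, concerns maps that preserve distances. The other goes back to Liouville and is due in its modern form to Gehring \cite{Ge}, Reshetnyak \cite{Re} and Ferrand \cite{Fe}. It concerns maps that preserve distances only infinitesimally, and only up to a variable factor. This paper deals with the subRiemannian version of the second theorem, which contains that of the first.

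A \emph{subRiemannian manifold} is here a connected smooth manifold $M$ with a bracket generating subbundle $\Delta\subset TM$ and a smooth inner product on $\Delta$. Its \emph{rank} is that of $\Delta$, and $d$ denotes its Carnot--Carath\'eodory distance. It is \emph{equiregular} if, for each $k$, the brackets of length at most $k$ of sections of $\Delta$ span a subbundle. In a \emph{rank-varying} structure, $\Delta$ is replaced by a bracket generating family of vector fields that need not be pointwise independent; see \cite{ABB}.

Capogna and Le Donne \cite{CL} proved that isometries are smooth wherever the structure is equiregular. Yan, Zhang and Zhang \cite{YZZ} recently removed this restriction, even for rank-varying structures. Less is known about conformal maps. Recall that a homeomorphism $f$ is \emph{$1$-quasiconformal} if
\[
H_f(x)=\limsup_{\rho\to0}\frac{\sup\{d(f(x),f(y)):d(x,y)\le\rho\}}{\inf\{d(f(x),f(y)):d(x,y)\ge\rho\}}
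\]
is bounded and equals $1$ almost everywhere. Such maps are smooth in Carnot groups, by Capogna and Cowling \cite{CC}, and in contact manifolds, by Capogna, Citti, Le Donne and Ottazzi \cite{CCLO}. The latter authors conjectured that the same holds in all equiregular manifolds. They reduced the conjecture to gradient estimates for the subelliptic $p$-Laplacian. Estimates of this kind were obtained in step two by Citti and Mukherjee \cite{CM}; to our knowledge they are not available in general.

We call a homeomorphism $f:M\to N$ \emph{metrically conformal} if the limit
\[
\lambda_f(x)=\lim_{\substack{y,z\to x\\ y\ne z}}\frac{d(f(y),f(z))}{d(y,z)}
\]
exists in $(0,\infty)$ for every $x$. The function $\lambda_f$ is then continuous. Isometries are the case $\lambda_f\equiv1$. Our main results are the following.

\begin{theorem}\label{A}
Every metrically conformal homeomorphism between subRiemannian manifolds of dimension at least $2$ is a $C^\infty$ diffeomorphism.
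\end{theorem}

\begin{theorem}\label{B}
Every $1$-quasiconformal map between equiregular subRiemannian manifolds of Hausdorff dimension $Q\ge2$ is a $C^\infty$ diffeomorphism.
\end{theorem}

Theorem \ref{A} extends the main theorem of \cite{CL}, and the constant rank case of \cite{YZZ}, from isometries to conformal maps. Theorem \ref{B} is the conjecture of \cite{CCLO}. In view of \cite{YZZ}, one might expect Theorem \ref{A} to hold for rank-varying structures too. It does not.

\begin{theorem}\label{C}
For all $n\ge2$ and $k\ge1$ there are two real analytic rank-varying structures on $\R^n$, both Riemannian outside the origin, and a metrically conformal $C^k$ diffeomorphism between them that is not $C^\infty$.
\end{theorem}

Theorems \ref{A} and \ref{B} are proved together, in two steps. Both steps involve \emph{asymptotically similar} maps (Definition \ref{def}). Roughly, these are maps whose horizontal differential is conformal and is nearly constant, in the mean, on every small ball.

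\begin{theorem}\label{reg}
Let $\Omega$ and $N$ be subRiemannian manifolds of the same rank, with $\Omega$ equiregular and $\dim N\ge3$. Every asymptotically similar map $F:\Omega\to N$ is smooth.
\end{theorem}

The dimension of $\Omega$ may exceed that of $N$. This lets us replace a non-equiregular domain by its Rothschild--Stein lift.

\begin{theorem}\label{flat}
Let $f:M\to N$ be a homeomorphism, with $\dim M\ge3$.
\begin{enumerate}
\item[(i)] If $f$ is as in Theorem \ref{B}, then $f$ is asymptotically similar.
\item[(ii)] If $f$ is as in Theorem \ref{A}, then every point of $M$ lies in the image of a submersion $\pi:\Omega\to M$ such that $\Omega$ is equiregular and $f\circ\pi$ is asymptotically similar.
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{reg} uses neither an invariant volume nor the $p$-Laplacian. We linearize the first order equations of conformality, in the spirit of Reshetnyak's stability theory \cite{Re}, and use a variant of Simon's scaling argument \cite{Si}. In rank at least three, the key fact is that the horizontal conformal Killing operator has finite dimensional kernel on every Carnot group. For vector fields that are also required to be contact, finite dimensionality is due to Ottazzi and Warhurst \cite{OW}; we must do without that requirement. In rank two the kernel is infinite dimensional, and a second equation comes from a defining function of the target as a CR manifold. Both cases rest on Lemma \ref{chain}, whose proof resembles the Segre set technique \cite{BER}. Theorem \ref{flat} relies on the classification of conformal maps of Carnot groups \cite{CC,CO}, and on a stable form of the distance coordinates of \cite{YZZ}.

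Rank two has the following consequence. It requires no embeddability, pseudoconvexity or finite nondegeneracy; compare \cite{La}.

\begin{corollary}\label{CR}
A $C^1$ CR diffeomorphism between smooth abstract CR manifolds of CR dimension one and finite type is $C^\infty$.
\end{corollary}

One case is left open. We do not know whether a map between non-equiregular manifolds of constant rank must be smooth at the singular points if it is only assumed to be $1$-quasiconformal.

\section{Basic definitions and preliminary results}

Our arguments are local, and we shrink domains without comment. The constants in $\lesssim$ and $O(\cdot)$ are locally uniform. We let $r$ be the rank and $\kappa$ a bound for the steps of the structures involved. For a word $I=(i_1,\dots,i_k)$ we put $X^I=X_{i_1}\cdots X_{i_k}$ and $|I|=k$. For a vector valued function $u$, $Xu$ is the matrix $(X_iu_a)_{a,i}$. We write $|A|$ and $\|A\|$ for the Hilbert--Schmidt and operator norms of a matrix, $A^\circ$ for its trace free part, and $\CO(r)=\{A:(A^TA)^\circ=0\}$. The mean of $u$ over a ball $B$ is $u_B=\avg_Bu$.

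\subsection{Tangent cones and rescalings}\label{cones}

Let $\Omega$ be equiregular of dimension $\nu$, with its Popp measure and an orthonormal frame $X_1,\dots,X_r$. Complete this frame, by brackets $X_b$ of lengths $w_b$, to a frame $X_1,\dots,X_\nu$ adapted to the flag of the distribution. Set
\[
\Phi_{x,\rho}(\xi)=\exp\Big(\sum_b\rho^{w_b}\xi_bX_b\Big)(x),\qquad
\|\xi\|=\max_b|\xi_b|^{1/w_b},\qquad \Bx(t)=\{\|\xi\|\le t\}.
\]
The degree of a polynomial in $\xi$ is computed by giving $\xi_b$ the weight $w_b$. Let $\mathcal P_k$ be the space of polynomials of degree at most $k$.

We use the following standard facts \cite{RS,NSW,Be,Je}. The distance $d(x,\Phi_{x,\rho}(\xi))$ is comparable to $\rho\|\xi\|$. Small balls are doubling and satisfy the $L^2$ Poincar\'e inequality. Given $x_j\to x$ and $\rho_j\to0$, we always write
\[
\Phi_j=\Phi_{x_j,\rho_j},\qquad X^j_i=\Phi_j^*(\rho_jX_i).
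\]
The fields $X^j_i$ converge in $C^\infty_\loc(\R^\nu)$ to the left-invariant generators $\hat X_i$ of a Carnot group $\G_x$, written in exponential coordinates. The rescaled distances and Popp densities converge locally uniformly to those of $\G_x$. Finally, a distribution on a domain of a Carnot group that is killed by all $\hat X^I$ with $|I|=k$ is a polynomial of degree less than $k$; see \cite{FS}.

\subsection{Asymptotically similar maps}

We view the target $N$ as an open subset of $\R^n$. Let $Y=(Y_1,\dots,Y_r)$ be an orthonormal frame of $N$, regarded as an $n\times r$ matrix, and let $\Xi(y)$ be a smooth left inverse of $Y(y)$.

\begin{definition}\label{def}
A continuous map $F:\Omega\to N$ is \emph{asymptotically similar} if the following conditions hold locally.
\begin{enumerate}
\item[(A1)] $XF=Y(F)g$ in the sense of distributions, where $g\in L^2_\loc$ and $g\in\CO(r)$ a.e. The numbers $\lambda(x,\rho)=(\avg_{B(x,\rho)}|g|^2/r)^{1/2}$ are positive.
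\item[(A2)] If $x_j\to x$ and $\rho_j\to0$, then a subsequence of $g\circ\Phi_j/\lambda(x_j,\rho_j)$ converges in $L^2_\loc(\R^\nu)$ to a constant matrix $A$, which is then orthogonal.
\item[(A3)] $d(F(x),F(y))\lesssim\rho\lambda(x,\rho)$ whenever $d(x,y)\le\rho$ and $\rho$ is small.
\end{enumerate}
\end{definition}

Let $F$ be such a map. By (A2), locally uniformly as $\rho\to0$,
\begin{equation}\label{vmo}
\avg_{B(x,\rho)}|g-g_{B(x,\rho)}|^2=o(\lambda(x,\rho)^2).
\end{equation}
Likewise $\lambda(y,t)/\lambda(x,\rho)\to1$ if $d(x,y)\le\rho$ and $\rho/2\le t\le\rho$. By iteration, for $d(x,y)\le\rho$ and $t\le\rho$,
\begin{equation}\label{slow}
\lambda(y,t)\lesssim(\rho/t)^{1/10}\lambda(x,\rho),\qquad
\rho^{1/10}\lesssim\lambda(x,\rho)\lesssim\rho^{-1/10}.
\end{equation}
In particular $F$ is locally $\frac12$-H\"older. Along a sequence as in (A2) we put
\[
F_j=F\circ\Phi_j,\qquad y_j=F(x_j),\qquad y=F(x),\qquad \sigma_j=\rho_j\lambda(x_j,\rho_j).
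\]
The maps $(F_j-y_j)/\sigma_j$ are equicontinuous by (A3) and \eqref{slow}. Their $X^j$-derivatives tend to $Y(y)A$. Hence
\begin{equation}\label{linear}
(F_j-y_j)/\sigma_j\to Y(y)A\xi'\quad\text{locally uniformly},\qquad\xi'=(\xi_1,\dots,\xi_r).
\end{equation}

By (A2), $\det g_B$ is nonzero for small balls $B$, and it has the same sign on overlapping balls of comparable size. After changing the sign of $Y_r$ if necessary, Lebesgue's differentiation theorem therefore gives $\det g\ge0$ a.e. When $r=2$ we set $L=\frac12(X_1-iX_2)$ and $L'=\frac12(Y_1-iY_2)$. Then (A1) says that, for smooth $u$,
\begin{equation}\label{cr}
\bar L(u\circ F)=(g_{11}-ig_{21})\,(\bar L'u)\circ F .
\end{equation}

\subsection{Linear equations on Carnot groups}

Let $\G$ be a Carnot group of step at most $\kappa$, and let $W$ be a complex linear combination of the $\hat X_i$. Since $\operatorname{ad}_W^\kappa=0$, the identity
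\begin{equation}\label{binom}
W^mV=\sum_{l=0}^m\binom ml(\operatorname{ad}_W^lV)\,W^{m-l}
\end{equation}
gives
\begin{equation}\label{comm}
W^ku=0\quad\Longrightarrow\quad W^{k+\kappa-1}\hat X_iu=0 .
\end{equation}

\begin{lemma}\label{chain}
Suppose that $W_1,\dots,W_q$ span the complexified first layer, and let $m\ge1$. For large $k$, every $\hat X^I$ with $|I|=k$ is a linear combination of the operators $\hat X^JW_i^m$ with $|J|=k-m$. In particular, a distribution killed by all the $W_i^m$ is a polynomial.
\end{lemma}

\begin{proof}
Let $u$ be a polynomial killed by all the $W_i^m$, and extend it to the complexification $\G_\C$. The $W_i$ generate the Lie algebra. So for some fixed indices $i_1,\dots,i_l$, the image of $t\mapsto e^{t_1W_{i_1}}\cdots e^{t_lW_{i_l}}$, $t\in\C^l$, has nonempty interior in $\G_\C$. We have
\[
u(e^{t_1W_{i_1}}\cdots e^{t_lW_{i_l}})=\sum_\alpha\frac{t^\alpha}{\alpha!}\,(W_{i_1}^{\alpha_1}\cdots W_{i_l}^{\alpha_l}u)(0).
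\]
By \eqref{comm}, a term vanishes unless $\alpha_h<m+\kappa(\alpha_{h+1}+\dots+\alpha_l)$ for every $h$. Thus $u$ is determined by a fixed finite list of numbers, and such polynomials form a finite dimensional space. For large $k$, this space contains no nonzero homogeneous polynomial of degree $k$.

The pairing $(D,u)\mapsto Du(0)$ between the span of the $\hat X^I$ with $|I|=k$ and the homogeneous polynomials of degree $k$ is perfect. If $u$ annihilates all the $\hat X^JW_i^m$ in this pairing, then $W_i^mu=0$ for all $i$, so $u=0$. Hence these operators span.
\end{proof}

For $v$ with values in $\R^r$, the \emph{conformal Killing operator} is
\[
Sv=\big(Xv+(Xv)^T\big)^\circ .
\]
We write $\hat S$ and $S^j$ for the same operator built from $\hat X$ and $X^j$.

\begin{lemma}\label{korn}
Let $r\ge3$.
\begin{enumerate}
\item[(i)] For $k$ large, depending only on $r$ and $\kappa$, every $\hat X^Iv_a$ with $|I|=k$ is a linear combination of the $\hat X^J(\hat Sv)_{bc}$ with $|J|=k-1$. In particular, if $\hat Sv$ is a polynomial then so is $v$.
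\item[(ii)] Let $K\subset\Omega$ be compact. If $v$ is supported in $K$ and $v,Xv\in L^2$, then
$\|Xv\|_2\le C_K(\|Sv\|_2+\|v\|_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) It suffices to treat the free group of step $\kappa$. We compute modulo left-invariant derivatives of the entries of $\hat Sv$. For $\zeta\in\C^r$ put $X_\zeta=\sum\zeta_i\hat X_i$ and $v_\zeta=\sum\zeta_av_a$. If $\zeta$ is null, that is, $\zeta\cdot\zeta=0$, then $X_\zeta v_\zeta=0$.

Given a null $\zeta\ne0$, choose a null $\zeta'$ with $\zeta\cdot\zeta'=1$. Choose also $e$ orthogonal to both, with $e\cdot e=1$; this is possible because $r\ge3$. The vector $\zeta+\tau e-\frac12\tau^2\zeta'$ is null for all $\tau$. Comparing the coefficients of $1,\tau,\tau^2$ gives
\[
X_\zeta v_\zeta=0,\qquad X_\zeta v_e=-X_ev_\zeta,\qquad X_\zeta v_{\zeta'}=2X_ev_e-X_{\zeta'}v_\zeta .
\]
By \eqref{comm}, $X_\zeta^{2\kappa+1}$ kills $v_\zeta$, $v_e$ and $v_{\zeta'}$. The vectors $\zeta$, $\zeta'$ and the admissible $e$ span $\C^r$, so $X_\zeta^{2\kappa+1}$ kills every $v_a$. Null vectors span $\C^r$, and Lemma \ref{chain} applies.

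(ii) By mollification we may assume that $v$ is smooth. On $\Omega$, brackets of length $\kappa+1$ are combinations of shorter ones with smooth coefficients. Hence the identities of (i) for the free group hold on $\Omega$ up to terms of lower order in the $X_i$. Let $\mathcal L=1+\sum X_i^*X_i$. For large $m$ we obtain
\[
\mathcal L^mv_a=D(Sv)+D'v,
\]
where $D$ and $D'$ have smooth coefficients and order at most $2m-1$ in the $X_i$.

Let $u\in L^2$. Using the Lax--Milgram theorem in a relatively compact neighborhood of $K$, solve $\mathcal Lh_1=X_i^*u$ and $\mathcal Lh_{l+1}=h_l$ for $l<m$. Then $\|h_1\|_2+\|Xh_1\|_2\lesssim\|u\|_2$. By \cite[Theorems 16 and 18]{RS}, each further inversion of $\mathcal L$ gains two horizontal derivatives in $L^2_\loc$. Thus $\|X^Jh_m\|_{L^2(K)}\lesssim\|u\|_2$ for $|J|\le2m-1$. Therefore
\[
\Big|\int uX_iv_a\Big|=\Big|\int h_m\,\mathcal L^mv_a\Big|\lesssim\|u\|_2\,(\|Sv\|_2+\|v\|_2).\qedhere
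\]
\end{proof}

The next lemma replaces Lemma \ref{korn} in rank two. In it, $L=\frac12(\hat X_1-i\hat X_2)$ and $\omega=\xi_1+i\xi_2$.

\begin{lemma}\label{crliou}
Let $r=2$, and let $\psi$ be a polynomial in $\omega,\bar\omega$ with $\psi_{\bar\omega}\not\equiv0$. Let $u:\G\to\C$ be continuous and of polynomial growth. If $\bar Lu$ is a polynomial and $L^m\bar L\Re(\psi u)=0$ for some $m$, then $u$ is a polynomial.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the space of distributions killed by some power of $L$. It contains the polynomials. It is stable under multiplication by polynomials and, by \eqref{comm}, under $\bar L$. Since $L\bar u$ is a polynomial, $\bar u\in\mathcal N$, and hence $\bar L(\bar\psi\bar u)\in\mathcal N$. The second hypothesis now gives $\bar L(\psi u)\in\mathcal N$, so $\psi_{\bar\omega}u\in\mathcal N$. The function $\psi_{\bar\omega}u$ is also killed by a power of $\bar L$. By Lemma \ref{chain}, it is a polynomial.

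Write $\xi=(\omega,t)$. Dividing by $\psi_{\bar\omega}$ and using continuity, we see that $u$ is a finite sum $\sum u_\alpha(\omega)t^\alpha$, with each $u_\alpha$ continuous and of polynomial growth. Now $\bar L=\partial_{\bar\omega}+\sum_{b>2}c_b\partial_{\xi_b}$, where $c_b$ is a homogeneous polynomial of degree $w_b-1$. The sum strictly lowers the weighted degree in $t$. We argue by descending induction on the degree of $t^\alpha$. At each stage $\partial_{\bar\omega}u_\alpha$ is a polynomial. So $u_\alpha$ is a polynomial plus an entire function of polynomial growth, hence a polynomial.
\end{proof}

\subsection{Approximation by polynomials}

We say that $F:\Omega\to\R^n$ \emph{has order $\beta$} if for each $x$ there is a smooth map $P_x$ with
\[
|F-P_x|\lesssim d(x,\cdot)^\beta
\]
and with all derivatives bounded locally uniformly in $x$. Since $d(x,y)\lesssim|x-y|^{1/\kappa}$, the converse of Taylor's theorem shows that a map having arbitrarily large orders is smooth.

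For smooth $q$, one-dimensional interpolation along the flow of $X_i$ gives
\begin{equation}\label{interp}
\rho|X_iq(y)|\lesssim\sup_{B(y,\rho)}|q|+\rho^m\|q\|_{C^m}.
\end{equation}
If $F$ has order $\beta>1$, then $XF(y)=XP_y(y)$ for all $y$. Applying \eqref{interp} to $P_x-P_y$ with $\rho=d(x,y)$, we get
\begin{equation}\label{grad}
|X(F-P_x)|\lesssim d(x,\cdot)^{\beta-1}.
\end{equation}

Fix an integer $k\ge1$ and $s\in(k,k+1)$, and put
\[
E(x,\rho)=\min_{p\in\mathcal P_k^n}\ \sup_{\Bx(1)}|F\circ\Phi_{x,\rho}-p|.
\]
An \emph{$s$-blow-up} of $F$ is a locally uniform limit
\[
v=\lim v_j,\qquad v_j=(F\circ\Phi_j-p_j)/\eps_j,
\]
that satisfies $|v(\xi)|\le C(1+\|\xi\|)^s$. Here $x_j\to x\in\Omega$, $\rho_j\to0$, $\eps_j=E(x_j,\rho_j)\ge\rho_j^s$, and $p_j$ realizes the minimum.

\begin{lemma}\label{simon}
If $F$ is locally $\frac12$-H\"older and all its $s$-blow-ups are polynomials, then $F$ has order $s$.
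\end{lemma}

\begin{proof}
Let $\Omega'\Subset\Omega$ be a small ball, and let $d_x=d(x,\Omega\setminus\Omega')$. For $\mu>0$ the number
\[
T_\mu=\sup_{x\in\Omega',\ 0<\rho\le d_x}\frac{d_x^s\,E(x,\rho)}{\rho^s+\mu\rho^{1/2}}
\]
is finite. If it stays bounded as $\mu\to0$, then $E(x,\rho)\lesssim\rho^s$. The best approximations at dyadic scales, read in the chart $\Phi_{x,1}$, then converge to the required $P_x$.

Otherwise, choose $\mu_j\to0$ and pairs $(x_j,\rho_j)$ realizing at least half of $T_{\mu_j}\to\infty$. Since $E$ is bounded, $\rho_j/d_{x_j}\to0$. Also $\eps_j\ge\rho_j^s$ for large $j$. By the choice of these pairs,
\begin{equation}\label{two}
E(y,t)\lesssim\eps_j\max\{(t/\rho_j)^s,(t/\rho_j)^{1/2}\}\qquad\text{if }\ d(y,x_j),\,t\le d_{x_j}/2 .
\end{equation}
Compare the best approximations at $x_j$ on the scales $2^l\rho_j$. As $k<s$, this gives $|v_j|\le CR^s$ on $\Bx(R)$ for each $R\ge1$ and large $j$, with $C$ independent of $R$.

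Next we prove equicontinuity. Let $y\in\Phi_j(\Bx(R))$, and let $q_y$ be the best approximation at $(y,\rho_j)$. Regard $q_y$ and $p_j$ as functions on $\Omega$. The best approximations at $y$ on the scales $2^{-l}\rho_j$ and $2^{-l-1}\rho_j$ differ by a polynomial that is $O(2^{-l/2}\eps_j)$ on the smaller box. On $B(y,2^{-h}\rho_j)$, $h\ge l$, this polynomial oscillates by $O(2^{-l/2}2^{l-h}\eps_j)$. Summing over $l\le h$ and using \eqref{two}, we find that $F-q_y$ oscillates by $O(2^{-h/2}\eps_j)$ on that ball.

The function $q_y-p_j$ is $O(\eps_j)$ on a ball $B(y,c\rho_j)$, and all its $C^m$ norms are $O(\rho_j^{-k})$. By \eqref{interp} with $m$ large, $\rho_j|X(q_y-p_j)|\lesssim\eps_j$ on $B(y,c\rho_j/2)$. Hence the $v_j$ are equicontinuous on $\Bx(R)$.

A subsequence thus converges to an $s$-blow-up $v$, whose distance from $\mathcal P_k^n$ on $\Bx(1)$ is $1$. But $v$ is a polynomial of growth $s<k+1$, so $v\in\mathcal P_k^n$. This is a contradiction.
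\end{proof}

\subsection{A normal form in rank two}

\begin{lemma}\label{normal}
Let $r=2$ and $n\ge3$, and fix $K>\kappa$. For each $y\in N$ and each small $\sigma>0$, there are smooth complex functions $z,W$ and a smooth real function $h$ near $y$ with the following properties. The constants are locally uniform in $y$ and may depend on $R$ and $J$.
\begin{enumerate}
\item[(i)] The function $z$ is independent of $\sigma$ and has bounded derivatives, $z(y)=0$, $\bar L'z(y)=0$ and $|L'z(y)|\gtrsim1$.
\item[(ii)] On $B(y,R\sigma)$ we have $|W|\lesssim1$, $|\bar L'z|\lesssim\sigma^K$ and $|\bar L'W|\lesssim\sigma^{K-\kappa}$.
\item[(iii)] $\Im W=\varphi(z/\sigma)+\sigma h$. Here $\varphi$ is a real polynomial on $\C$ of degree at most $\kappa$, all of whose monomials are divisible by $z\bar z$, and $\max_{|z|\le1}|\varphi|=1$.
\item[(iv)] On $B(y,R\sigma)$ we have $|(\sigma Y)^Jh|\lesssim\min\{1,\sigma^{|J|-\kappa-1}\}$ for every word $J$.
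\end{enumerate}
\end{lemma}

\begin{proof}
Solving for Taylor coefficients, we find $n-1$ complex functions that vanish at $y$, have independent differentials, and are killed by $\bar L'$ to order $K$ at $y$. After a complex linear change they are $z$ and $w=t+i\phi(z,t)$. Here $(z,t)\in\C\times\R^{n-2}$ are coordinates centered at $y$, and $\phi$ is $\R^{n-2}$-valued with $\phi(0)=0$ and $d\phi(0)=0$. Successive substitutions $w\mapsto w-cz^l$, for $l=2,\dots,\kappa$, remove the terms in $z^l$ and $\bar z^l$ from the Taylor polynomial $\phi^0$ of order $\kappa$ of $\phi(\cdot,0)$. These are finitely many algebraic operations on jets, so all bounds are locally uniform. From the equations for $L'\bar z$ and $L'\bar w$ we get
\begin{equation}\label{Lprime}
L'=(L'z)\Big(\partial_z+i\big((1-i\phi_t)^{-1}\phi_z\big)\cdot\partial_t\Big)+O(|(z,t)|^K).
\end{equation}

Suppose that $\phi^0=0$. Then the $t$-components of $Y_1$ and $Y_2$ are $O(|z|^\kappa)$ on $\{t=0\}$. All brackets of length at most $\kappa$ are then tangent to $\{t=0\}$ at $y$, which is impossible. By compactness, $\phi^0$ is locally bounded away from zero. Let $\Lambda$ be the maximum on $\{|z|\le\sigma\}$ of the absolute values of the components of $\phi^0$. Then $\sigma^\kappa\lesssim\Lambda\lesssim\sigma^2$.

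Use the coordinates $\hat z=z/\sigma$ and $\hat t=t/\Lambda$. The function $\phi(z,0)-\phi^0(z)$ vanishes to order $\kappa+1$. The difference $\phi(z,t)-\phi(z,0)$ is $t$ multiplied by a smooth matrix that vanishes at the origin. Hence $(\phi-\phi^0)/(\sigma\Lambda)$ is bounded in every $C^m$ on compact sets of the new coordinates. By \eqref{Lprime}, so are the fields $\sigma Y_a$. Moreover, their $\hat z$-components are uniformly bounded. Their $\hat t$-components are polynomials in $\hat z$ with bounded coefficients, up to errors $O(\sigma)$ on compact sets. Thus, for small $\sigma$, the ball $B(y,R\sigma)$ lies in a compact set depending only on $R$.

Choose a component $b$ at which $\Lambda$ is attained, and put
\[
W=w_b/\Lambda,\qquad\varphi(\hat z)=\phi^0_b(\sigma\hat z)/\Lambda,\qquad h=(\phi_b-\phi_b^0)/(\sigma\Lambda).
\]
All the assertions follow. The second bound in (iv) holds because $(\sigma\Lambda)^{-1}\lesssim\sigma^{-\kappa-1}$.
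\end{proof}

\section{Proofs}

\subsection{Proof of Theorem \ref{flat}(i)}

We use the following properties of $f$ from \cite{HK,MM} and \cite[Sections 1 and 3]{CCLO}. It is locally quasisymmetric. It satisfies (A1) with $\Omega=M$ and $g\in L^Q_\loc$. For Popp measures and open sets $U$,
\begin{equation}\label{area}
\int_U\|g\|^Q\,d\vol_M=\vol_N(f(U)).
\end{equation}

Let $x_j\to x$ and $\rho_j\to0$, and put $\tau_j=\sup_{B(x_j,\rho_j)}d(f(x_j),f(\cdot))$. Let $f_j$ be the map $f$ read in the chart $\Phi_j$ and in the analogous chart of $N$ with center $f(x_j)$ and scale $\tau_j$. The $f_j$ are uniformly quasisymmetric and normalized. A subsequence therefore converges locally uniformly to a quasisymmetric homeomorphism $\hat f$ of $\G_x$ onto $\G_{f(x)}$.

By \eqref{area}, the matrices $g_j=(\rho_j/\tau_j)\,g\circ\Phi_j$ are bounded in $L^Q_\loc$. Along a subsequence they converge weakly, and the limit is the horizontal differential $\hat g$ of $\hat f$. For every ball $B\subset\G_x$,
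\begin{equation}\label{lsc}
\int_B\|\hat g\|^Q\le\limsup_j\int_B\|g_j\|^Q\le\vol(\hat f(\bar B)).
\end{equation}
So $\|\hat g\|^Q$ is at most the volume derivative of $\hat f$ almost everywhere. By Pansu's theorem \cite{Pa}, this derivative is a.e.\ the Popp determinant of a graded isomorphism that equals $\hat g$ on the first layer. On the $l$-th layer, with Popp's inner product, such an isomorphism has norm at most $\|\hat g\|^l$. Its determinant is therefore at most $\|\hat g\|^Q$, with equality only if $\hat g\in\CO(r)$.

It follows that the two groups are isometrically isomorphic and that $\hat f$ is $1$-quasiconformal. By \cite{CC} and \cite[Theorem 4.1]{CO}, a $1$-quasiconformal map of a Carnot group of dimension at least $3$ is either affine, or given by the action of a rank one simple group on the one-point compactification. In the second case $\hat f$ fixes infinity, being a global homeomorphism, and is again affine. Thus $\hat g$ is a nonzero constant, and the two ends of \eqref{lsc} are equal.

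Now $\|g_j\|=|g_j|/\sqrt r$ and $\|\hat g\|=|\hat g|/\sqrt r$. By uniform convexity, $g_j\to\hat g$ strongly in $L^Q_\loc$. Hence $\rho_j\lambda(x_j,\rho_j)/\tau_j\to\|\hat g\|>0$, and (A2) follows. So does (A3), since the sequence was arbitrary. \qed

\subsection{Proof of Theorem \ref{flat}(ii)}

We first recall Agrachev's theorem on smooth points; see \cite[Theorem 1 and Lemma 2]{Ag}, \cite[Theorem 11.8]{ABB} and \cite[Lemma 2.2]{YZZ}. Suppose that the closed ball of radius $2R$ about $p$ is compact. Then there is an open dense set $\Sigma_p\subset B(p,R)$ with two properties.
\begin{enumerate}
\item[(S1)] For $q\in\Sigma_p$, the function $d(\cdot,q)^2$ is smooth near $p$. Its differential at $p$ is an open map of $q$.
\item[(S2)] If frames $X^{(l)}$ converge smoothly to $X$ and $q_l\to q\in\Sigma_p$, then $d_l(\cdot,q_l)^2\to d(\cdot,q)^2$ smoothly near $p$.
\end{enumerate}
For (S2), recall that the minimizer from $p$ to $q$ is unique, not abnormal, and has nonconjugate endpoints. The perturbed minimizers converge to it, so they are normal with convergent covectors. The inverse function theorem for the exponential map then applies.

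Let $X_1,\dots,X_r$ be an orthonormal frame of $M$. By the lifting theorem \cite[Theorem 4]{RS}, there are an equiregular $\Omega$ and a submersion $\pi:\Omega\to M$ onto a neighborhood of the given point, such that an orthonormal frame of $\Omega$ projects to $X_1,\dots,X_r$. The map $F=f\circ\pi$ is locally Lipschitz, so $XF=Y(F)g$ with $g$ locally bounded. It sends the integral curves of $\sum c_iX_i$ to curves of speed $|c|\,\lambda_f\circ\pi$. Hence $g^Tg=(\lambda_f\circ\pi)^2I$ a.e. The same argument applies to $f^{-1}$, so the ranks agree. This proves (A1) and (A3).

For (A2) we use the scaling maps of Nagel, Stein and Wainger \cite{NSW}, in the form given in \cite{SS}. Let $D\subset\R^n$ be the unit ball. For $p$ in a compact subset of $M$ and small $\rho$, there is an embedding $\Psi_{p,\rho}:D\to M$ with $\Psi_{p,\rho}(0)=p$ and $B(p,c\rho)\subset\Psi_{p,\rho}(\frac12D)$. The fields $\Psi_{p,\rho}^*(\rho X_i)$ are bounded in every $C^m$ and satisfy H\"ormander's condition uniformly.

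Put $\eta^q=\Xi(q)(\cdot-q)$ on $N$, and define $\chi^p$ on $M$ in the same way. Read the two frames, the map $f$, and the functions $\chi^p/\rho$ and $\eta^{f(p)}/(\lambda_f(p)\rho)$ in the charts $\Psi_{p,\rho}$ and $\Psi_{f(p),\lambda_f(p)\rho}$. The two functions have bounded horizontal derivatives of all orders, so they are bounded in every $C^m$. Let $\mathcal S$ be the set of subsequential limits $(\tilde X,\tilde Y,\tilde f,\tilde\chi,\tilde\eta)$ of these data as $\rho\to0$, with $p$ varying. The convergence is uniform for the maps and smooth for the rest. In each limit $\tilde X\tilde\chi=\tilde Y\tilde\eta=I$, and $\tilde f$ is an isometry between the balls of radius $c/4$ about $0$. A diagonal argument shows that $\mathcal S$ is sequentially compact.

We claim that each $\tilde f$ is smooth near $0$, and that convergence in $\mathcal S$ implies smooth convergence of the maps near $0$. The sets $\Sigma_0$ of the source and of the target are open and dense. By (S1), as in \cite{YZZ}, we can choose $q_1,\dots,q_n\in\Sigma_0$ with $\tilde f(q_i)\in\Sigma_0$ such that the functions $d(\cdot,\tilde f(q_i))^2$ are coordinates near $0$. Their compositions with $\tilde f$ are the smooth functions $d(\cdot,q_i)^2$. So $\tilde f$ is smooth near $0$. If $\tilde f_l\to\tilde f$ in $\mathcal S$, then
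\[
d_l(\tilde f_l(\cdot),\tilde f_l(q_i))^2=d_l(\cdot,q_i)^2,
\]
and (S2) gives smooth convergence.

By compactness, the maps $\tilde f$ are uniformly $C^2$ on a fixed neighborhood of $0$. The matrix $A=\tilde X(\tilde\eta\circ\tilde f)(0)$ is orthogonal. Integrating along minimizers from $0$, we obtain
\begin{equation}\label{quad}
|\tilde\eta\circ\tilde f-A\tilde\chi|\le C\,d(0,\cdot)^2
\end{equation}
on a fixed ball, with $C$ independent of the element of $\mathcal S$.

Now let $x_j\to x$ in $\Omega$ and $\rho_j\to0$. Put $p_j=\pi(x_j)$ and $\lambda_j=\lambda_f(p_j)$. Fix $R$ and a small $\theta$, and apply \eqref{quad} to a limit at the scales $\rho_j/\theta$. Along a subsequence there is an orthogonal $A_\theta$ with
\[
\limsup_j\ \sup_{B(p_j,R\rho_j)}\rho_j^{-1}\big|\lambda_j^{-1}\eta^{f(p_j)}\circ f-A_\theta\chi^{p_j}\big|\le CR^2\theta .
\]
We also have $\chi^{p_j}\circ\pi\circ\Phi_j/\rho_j\to\xi'$. Let $\theta\to0$ and pass to a diagonal subsequence. Then $\eta^{f(p_j)}\circ F_j/(\lambda_j\rho_j)\to A\xi'$ locally uniformly, with $A$ orthogonal. Differentiating, we find that $g\circ\Phi_j/\lambda_j\to A$ weakly. The norms of these matrices converge locally uniformly to $\sqrt r=|A|$. So the convergence is strong in $L^2_\loc$, which proves (A2). \qed

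\subsection{The first step in rank at least three}

In this subsection and the next two, $F$ is as in Theorem \ref{reg}.

\begin{proposition}\label{first3}
If $r\ge3$, then $F$ has order $3/2$.
\end{proposition}

\begin{proof}
Put
\[
e(x,\rho)=\max\Big\{\rho^{1/2},\ \big(\avg_{B(x,\rho)}|g-g_{B(x,\rho)}|^2\big)^{1/2}\Big\}.
\]
Fix $x_0$. We will find $\theta\in(0,1)$ such that
\begin{equation}\label{decay}
e(x,\theta\rho)\le\theta^{1/2}e(x,\rho)
\end{equation}
for $x$ near $x_0$ and $\rho$ small. Then $e\lesssim\rho^{1/2}$, and $g$ is $\frac12$-H\"older by Campanato's argument. Let $\xi^x$ consist of the first $r$ components of $\Phi_{x,1}^{-1}$. Then $P_x=F(x)+Y(F(x))g(x)\xi^x$ satisfies $|X(F-P_x)|\lesssim d(x,\cdot)^{1/2}$, and the proposition follows.

Suppose that \eqref{decay} fails along $x_j\to x_0$ and $\rho_j\to0$. Write $B_j=B(x_j,\rho_j)$ and $e_j=e(x_j,\rho_j)$. Choose a value $A_j\in\CO(r)$ of $g$ with $\avg_{B_j}|g-A_j|^2\le4e_j^2$. By \eqref{vmo} and \eqref{slow}, $|A_j|$ is comparable to $\lambda(x_j,\rho_j)$, and $e_j=o(|A_j|)$. Put
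\[
R_j=A_j/\|A_j\|,\qquad u_j=R_j^T\big(\Xi(y_j)F-A_j\xi^{x_j}\big).
\]
Then
\begin{equation}\label{Xu}
Xu_j=R_j^T(g-A_j)+O(\sigma_j|g|+\rho_j|A_j|).
\end{equation}
The error has quadratic mean $O(\rho_j^{4/5})=o(e_j)$ on $B_j$. Since $g$ and $A_j$ lie in $\CO(r)$,
\[
\big(A_j^T(g-A_j)+(g-A_j)^TA_j\big)^\circ=-\big((g-A_j)^T(g-A_j)\big)^\circ .
\]
Up to the same error, therefore,
\[
|Su_j|\lesssim m_j:=\min\{|g-A_j|,\ |g-A_j|^2/|A_j|\}.
\]

We claim that $\avg_{\frac12B_j}m_j^2=o(e_j^2)$. Fix $\tau\in(0,1)$, and let $Z\subset\frac12B_j$ be the set where $|g-A_j|>2\tau|A_j|$. Outside $Z$ we have $m_j\le2\tau|g-A_j|$. For a Lebesgue point $y\in Z$, the inequality
\[
\avg_{B(y,t)}|g-A_j|^2\ge\tau^2|A_j|^2
\]
holds for small $t$. For large $j$ it fails when $\rho_j/100\le t\le\rho_j/2$, because $e_j=o(|A_j|)$. By Vitali's lemma, $Z$ is covered, up to a null set, by balls $5B'\subset B_j$, where the $B'$ are disjoint and the inequality holds on $B'$ but fails on $5B'$. On $Z\cap5B'$ we then have $|g-A_j|\le2|g-g_{5B'}|$. By \eqref{vmo}, the mean of $|g-g_{5B'}|^2$ over $5B'$ is $o(|A_j|^2)$. Hence
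\[
\int_Z|g-A_j|^2\le o(|A_j|^2)\sum\vol(B')\le o(1)\,\tau^{-2}\int_{B_j}|g-A_j|^2 .
\]
Letting $j\to\infty$ and then $\tau\to0$ proves the claim.

Let $v_j=(u_j-(u_j)_{B_j})\circ\Phi_j/(\rho_je_j)$, and let $\hat B_t$ be the ball of radius $t$ about $0$ in $\G_{x_0}$. Then $X^jv_j$ is bounded in $L^2(\hat B_{1/2})$, and $S^jv_j\to0$ in $L^2(\hat B_{1/4})$. The Poincar\'e inequality on $B_j$ bounds $v_j$ in $L^2$. On balls of radius $t\rho_j$, it shows that $v_j$ is $O(t)$-close in $L^2(\hat B_{1/4})$ to a step function on a partition of bounded cardinality. So a subsequence converges in $L^2(\hat B_{1/4})$ to some $v$ with $\hat Sv=0$. By Lemma \ref{korn}(i), $v$ is a polynomial of bounded degree.

The inequality of Lemma \ref{korn}(ii) holds for the fields $X^j$, with a constant independent of $j$, by scaling. Applying it to a cutoff of $v_j-v$ gives $X^jv_j\to\hat Xv$ in $L^2(\hat B_{1/8})$. By equivalence of norms on polynomials, $|\hat Xv-\hat Xv(0)|\le C\theta$ on $\hat B_{2\theta}$. Here $C$ depends neither on $\theta$ nor on the sequence. By \eqref{Xu}, the quadratic mean oscillation of $g$ on $B(x_j,\theta\rho_j)$ is at most $(C'\theta+o(1))e_j$. If $\theta$ was chosen small enough that $C'\theta<\theta^{1/2}$, this contradicts the failure of \eqref{decay}.
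\end{proof}

\subsection{The first step in rank two}\label{notation}

We begin with notation that will also serve in the iteration. Let $v$ be an $s$-blow-up of $F$, and put $\delta_j=\eps_j/\sigma_j$, so that $\delta_j\ge\rho_j^s$. We pass to subsequences freely. For distributions $a_j,b_j$ we write $a_j\equiv b_j$ if, for all sufficiently long words $I$,
\[
\delta_j^{-1}(X^j)^I(a_j-b_j)\to0\quad\text{in the sense of distributions}.
\]
We call a sequence \emph{tame} if it has the form $\rho_j^{-C}q_j\circ\Phi_j$, with the $q_j$ bounded in every $C^m$ near $x_j$. Tame sequences form an algebra, which contains the components of $p_j$ and of $p_j/\sigma_j$. We shall use three simple rules.
\begin{itemize}
\item Tame sequences are $\equiv0$, and so are sequences that are $o(\delta_j)$ in $L^1_\loc$. In particular $F_j/\sigma_j\equiv\delta_jv$.
\item We have $a_j\equiv0$ if and only if $X_i^ja_j\equiv0$ for all $i$.
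\item If $u$ is a fixed distribution and $\delta_ju\equiv0$, then $u$ is a polynomial.
\end{itemize}
Let $\Pi_j=I-Y(y_j)\Xi(y_j)$. These projections converge to a projection $\Pi$ whose kernel is the horizontal space at $y$.

When $r=2$, apply Lemma \ref{normal} at $(y_j,\sigma_j)$, with $K$ large in terms of $s$. Denote the resulting objects by $z_j,W_j,\varphi_j,h_j$, and put
\[
U_j=z_j\circ F_j/\sigma_j,\qquad V_j=W_j\circ F_j,\qquad\ell_j=dz_j(y_j).
\]
We may assume that $\ell_j\to\ell$ and $\varphi_j\to\varphi$. The map $\ell$ is injective on $\ker\Pi$, and $\varphi_{z\bar z}\not\equiv0$. By \eqref{linear} and Lemma \ref{normal}(i), $U_j\to c\,\omega$ for some $c\ne0$. Set $\psi=\varphi_z(c\,\omega)$, so that $\psi_{\bar\omega}\not\equiv0$.

\begin{lemma}\label{limit2}
Let $r=2$. If
\begin{equation}\label{goal}
U_j\equiv\delta_j\,\ell v\qquad\text{and}\qquad\Im V_j\equiv2\delta_j\Re(\psi\,\ell v),
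\end{equation}
then $\ell v$ is a polynomial.
\end{lemma}

\begin{proof}
Write $L_j=\Phi_j^*(\rho_jL)$. By \eqref{cr}, (A2) and Lemma \ref{normal}(ii), both $\bar L_jU_j$ and $\bar L_jV_j$ are $O(\sigma_j^{K-\kappa})$ in $L^2_\loc$. For large $K$ this is $o(\delta_j)$. The first relation in \eqref{goal} then shows that $\bar L(\ell v)$ is a polynomial on $\G_x$.

Next, $L_j^m\bar L_jV_j=o(\delta_j)$ weakly. Expand $L_j^m\bar L_j\bar V_j$ by \eqref{binom}. Every term but one is a derivative of $L_j\bar V_j$, and so is $o(\delta_j)$ weakly. The remaining term is
\[
\rho_j^{m+1}\big(\Phi_j^*\operatorname{ad}_L^m\bar L\big)\bar V_j .
\]
The pull-back by $\Phi_j$ of a fixed smooth field is $O(\rho_j^{-\kappa})$ in $C^\infty_\loc$, and $V_j$ is locally bounded. So this term too is $o(\delta_j)$ weakly when $m$ is large. The second relation in \eqref{goal} now gives $L^m\bar L\Re(\psi\,\ell v)=0$ on $\G_x$ for large $m$. Lemma \ref{crliou} completes the proof.
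\end{proof}

\begin{proposition}\label{first2}
If $r=2$, then $F$ has order $5/4$.
\end{proposition}

\begin{proof}
Let $v$ be a $\frac54$-blow-up. By \eqref{linear} we have $\delta_j\to0$. By \eqref{slow}, $\sigma_j\lesssim\rho_j^{9/10}$ and $\delta_j\gtrsim\rho_j^{7/20}$, so $\sigma_j=o(\delta_j)$.

The sequence $T_j=\ell_j(p_j-y_j)/\sigma_j$ is tame. Taylor's formula for $z_j$ gives
\[
U_j=T_j+\delta_j\ell_jv_j+O(\sigma_j).
\]
In particular $T_j\to c\,\omega$. By Lemma \ref{normal}(iii) and (iv),
\[
\Im V_j=\varphi_j(U_j)+O(\sigma_j)=\varphi_j(T_j)+2\delta_j\Re(\psi\,\ell v)+o(\delta_j).
\]
Thus \eqref{goal} holds, and $\ell v$ is a polynomial.

Moreover, $X(\Pi_jF)=\Pi_j(Y(F)-Y(y_j))g$. Hence $X^j(\Pi_jF_j)/\sigma_j=O(\sigma_j)$ in $L^2_\loc$, so $\delta_j\Pi v\equiv0$ and $\Pi v$ is a polynomial. Therefore $v$ is a polynomial, and Lemma \ref{simon} applies.
\end{proof}

\subsection{The iteration step}

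\begin{proposition}\label{iterate}
If $F$ has order $\beta\ge5/4$, then it has order $s$ for every noninteger $s\in(\beta,\beta+\frac18]$.
\end{proposition}

\begin{proof}
By \eqref{grad}, $g=\Xi(F)XF$ is $\frac14$-H\"older. It vanishes nowhere, since a zero at $x$ would give $\lambda(x,\rho)\lesssim\rho^{1/4}$, contrary to \eqref{slow}. Let $v$ be an $s$-blow-up, with the notation of Section \ref{notation}. Now $\sigma_j/\rho_j$ has a positive limit, and $\delta_j\gtrsim\rho_j^{\beta-7/8}$. Therefore
\begin{equation}\label{small}
\rho_j^\beta+\rho_j^{2\beta-2}=o(\delta_j).
\end{equation}
Write $P=P_{x_j}$ and $G=\Xi(P)XP$. On each ball $B(x_j,R\rho_j)$, \eqref{grad} gives
\begin{equation}\label{gG}
g-G=\Xi(y_j)X(F-P)+O(\rho_j^\beta)=O(\rho_j^{\beta-1}).
\end{equation}

\emph{Vertical components.} Since $\Pi_jY(P)=O(\rho_j)$ on these balls,
\[
X(\Pi_jF)=\Pi_jY(F)g=\Pi_jY(P)G+O(\rho_j^\beta).
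\]
The main term on the right gives a tame sequence. By \eqref{small}, $\delta_j\Pi v\equiv0$, so $\Pi v$ is a polynomial.

\emph{Horizontal components when $r\ge3$.} Let $A_j=g(x_j)=G(x_j)$. Expanding $(g^Tg)^\circ=0$ by means of \eqref{gG}, we obtain
\[
0=(G^TG)^\circ+S\big(A_j^T\Xi(y_j)(F-P)\big)+O(\rho_j^\beta+\rho_j^{2\beta-2}).
\]
Compose with $\Phi_j$ and discard the tame terms. By \eqref{small}, $\delta_j\hat S\big(g(x)^T\Xi(y)v\big)\equiv0$. Lemma \ref{korn}(i) shows that $\Xi(y)v$ is a polynomial. Hence so is $v$.

\emph{Horizontal components when $r=2$.} We verify \eqref{goal}. Put $P_j=P\circ\Phi_j$. The sequence $T_j=z_j(P_j)/\sigma_j$ is tame, and $U_j-T_j=O(\rho_j^{\beta-1})$. More precisely,
\[
U_j-T_j=\ell_j(F_j-P_j)/\sigma_j+O(\rho_j^\beta)=\delta_j\ell_jv_j+\text{tame}+O(\rho_j^\beta).
\]
This gives the first relation in \eqref{goal}. It also gives
\begin{align*}
\varphi_j(U_j)&=\varphi_j(T_j)+2\Re\big((\varphi_j)_z(T_j)\,(U_j-T_j)\big)+O(\rho_j^{2\beta-2})\\
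&\equiv2\delta_j\Re(\psi\,\ell v).
\end{align*}

It remains to prove that $\sigma_j\,h_j\circ F_j\equiv0$. For a word $J$, put $H_J=((\rho_jY)^Jh_j)\circ F_j$. By Lemma \ref{normal}(iv), $|H_J|\lesssim\min\{1,\rho_j^{|J|-\kappa-1}\}$ on compact sets. The chain rule and \eqref{gG} give
\[
X_i^jH_J=\sum_a(G_{ai}\circ\Phi_j)\,H_{aJ}+O(\rho_j^{\beta-1}).
\]
By induction on $|I|$,
\[
(X^j)^IH_\emptyset=\sum_{|J|\le|I|}\rho_j^{|I|-|J|}\,(c_{I,J}\circ\Phi_j)\,H_J+\mathcal R_I .
\]
Here the $c_{I,J}$ are bounded in every $C^m$, and $\rho_j^{1-\beta}\mathcal R_I$ is bounded in the sense of distributions. The sum is $O(\rho_j^{|I|-\kappa-1})$. For long words, therefore, $\sigma_j(X^j)^IH_\emptyset$ is weakly $O(\rho_j^\beta)=o(\delta_j)$. This proves \eqref{goal}. By Lemma \ref{limit2}, $\ell v$ is a polynomial, and hence so is $v$.

In both cases Lemma \ref{simon} shows that $F$ has order $s$.
\end{proof}

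\subsection{Proof of Theorems \ref{reg}, \ref{A} and \ref{B}}

In Theorem \ref{reg} we have $r\ge2$, since $\dim N\ge3$. By Propositions \ref{first3} and \ref{first2}, $F$ has order $5/4$. By Proposition \ref{iterate}, it has arbitrarily large orders. Thus $F$ is smooth.

In dimension two, the maps of Theorems \ref{A} and \ref{B} are $1$-quasiconformal maps of Riemannian surfaces. In isothermal coordinates they are holomorphic or antiholomorphic. In higher dimension, Theorems \ref{flat} and \ref{reg} show that $f$, or $f\circ\pi$, is smooth. As $\pi$ is a submersion, $f$ is smooth in both cases. The inverse of a metrically conformal map is metrically conformal, and the inverse of a $1$-quasiconformal map is $1$-quasiconformal \cite{CCLO}. So $f^{-1}$ is smooth as well. \qed

\subsection{Proof of Theorem \ref{C}}

The construction is modeled on Meyerson's map from the Grushin plane to the Euclidean plane \cite{Me}. Use coordinates $(x,y)\in\R\times\R^{n-1}$. Fix $m\ge2$ with $2m-2\ge k$, and put $b_0=|y|^2$ and $b_1=|y|^2+|y|^{2m}$. For $b\in\{b_0,b_1\}$, consider the structure generated by
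\[
X^b_0=\partial_x,\qquad X^b_i=(3x^2+b)\,\partial_{y_i}-x\,(\partial_{y_i}b)\,\partial_x\quad(1\le i<n).
\]
These fields are independent outside the origin. They are bracket generating, because $[X_0^b,[X_0^b,X_i^b]]=6\,\partial_{y_i}$. The homeomorphism
\[
Z_b(x,y)=(x^3+bx,\ y)
\]
of $\R^n$ is a local diffeomorphism outside the origin. Its differential sends the $X_i^b$ to $3x^2+b$ times the standard basis vectors. Let $f=Z_{b_1}^{-1}\circ Z_{b_0}=(\tilde x,y)$. Outside the origin,
\begin{equation}\label{ex}
df(X_i^{b_0})=\lambda\,X_i^{b_1}\circ f,\qquad\lambda=\frac{3x^2+b_0}{3\tilde x^2+b_1}.
\end{equation}

Write $(x,y)=\rho(\alpha,\alpha')$ with $\alpha^2+|\alpha'|^2=1$. Then $\tilde x=\rho\,\gamma(\alpha,\alpha',\rho^{2m-2})$, where $\gamma(\alpha,\alpha',\tau)$ solves
\[
\gamma^3+(|\alpha'|^2+\tau|\alpha'|^{2m})\gamma=\alpha^3+|\alpha'|^2\alpha .
\]
Since $3\alpha^2+|\alpha'|^2>0$, the function $\gamma$ is smooth near $\tau=0$. Expanding in $\tau$ gives
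\[
\tilde x=x-\frac{x|y|^{2m}}{3x^2+|y|^2}+O(\rho^{4m-3}).
\]
The derivatives of order $l$ of the remainder are $O(\rho^{4m-3-l})$, so it is of class $C^{4m-4}\subset C^{2m-1}$. The fraction is homogeneous of degree $2m-1$ and smooth outside the origin, and it is not a polynomial. Hence $f$ is of class $C^{2m-2}$ but not $C^{2m-1}$. It is a diffeomorphism, since $df(0)=I$.

Finally, $\lambda\to1$ at the origin. So \eqref{ex} holds everywhere, with $\lambda$ continuous and positive. Thus $f$ matches the horizontal curves of the two structures and multiplies their speeds by $\lambda$. It is therefore metrically conformal. \qed

\subsection{Proof of Corollary \ref{CR}}

Choose smooth Hermitian metrics on the two complex tangent bundles. Finite type means that these bundles are bracket generating. On them, the differential of a $C^1$ CR diffeomorphism is a complex linear isomorphism of complex lines. It is therefore a similarity with continuous positive ratio. The map is then metrically conformal, and Theorem \ref{A} applies. \qed

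\begin{thebibliography}{CCLO}

\bibitem[Ag]{Ag} A. Agrachev, \emph{Any sub-Riemannian metric has points of smoothness}, Dokl. Math. 79 (2009), 45--47; extended version, arXiv:0808.4059.

\bibitem[ABB]{ABB} A. Agrachev, D. Barilari and U. Boscain, \emph{A comprehensive introduction to sub-Riemannian geometry}, Cambridge Univ. Press, 2020.

\bibitem[BER]{BER} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, \emph{Real submanifolds in complex space and their mappings}, Princeton Univ. Press, 1999.

\bibitem[Be]{Be} A. Bella\"iche, \emph{The tangent space in sub-Riemannian geometry}, Progr. Math. 144, Birkh\"auser, 1996, 1--78.

\bibitem[CCLO]{CCLO} L. Capogna, G. Citti, E. Le Donne and A. Ottazzi, \emph{Conformality and $Q$-harmonicity in sub-Riemannian manifolds}, J. Math. Pures Appl. 122 (2019), 67--124; arXiv:1603.05548.

\bibitem[CC]{CC} L. Capogna and M. Cowling, \emph{Conformality and $Q$-harmonicity in Carnot groups}, Duke Math. J. 135 (2006), 455--479.

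\bibitem[CL]{CL} L. Capogna and E. Le Donne, \emph{Smoothness of subRiemannian isometries}, Amer. J. Math. 138 (2016), 1439--1454.

\bibitem[CM]{CM} G. Citti and S. Mukherjee, \emph{Regularity of quasi-linear equations with H\"ormander vector fields of step two}, arXiv:2110.04377.

\bibitem[CO]{CO} M. Cowling and A. Ottazzi, \emph{Conformal maps of Carnot groups}, Ann. Acad. Sci. Fenn. Math. 40 (2015), 203--213.

\bibitem[Fe]{Fe} J. Lelong-Ferrand, \emph{Geometrical interpretations of scalar curvature and regularity of conformal homeomorphisms}, in Differential geometry and relativity, Reidel, 1976, 91--105.

\bibitem[FS]{FS} G. B. Folland and E. M. Stein, \emph{Hardy spaces on homogeneous groups}, Princeton Univ. Press, 1982.

\bibitem[Ge]{Ge} F. W. Gehring, \emph{Rings and quasiconformal mappings in space}, Trans. Amer. Math. Soc. 103 (1962), 353--393.

\bibitem[HK]{HK} J. Heinonen and P. Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. 181 (1998), 1--61.

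\bibitem[Je]{Je} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. 53 (1986), 503--523.

\bibitem[La]{La} B. Lamel, \emph{A smooth regularity theorem for nondegenerate CR-mappings}, arXiv:math/0012010.

\bibitem[MM]{MM} G. A. Margulis and G. D. Mostow, \emph{The differential of a quasi-conformal mapping of a Carnot--Carath\'eodory space}, Geom. Funct. Anal. 5 (1995), 402--433.

\bibitem[Me]{Me} W. Meyerson, \emph{The Grushin plane and quasiconformal Jacobians}, arXiv:1112.0078.

\bibitem[MS]{MS} S. B. Myers and N. E. Steenrod, \emph{The group of isometries of a Riemannian manifold}, Ann. of Math. 40 (1939), 400--416.

\bibitem[NSW]{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I}, Acta Math. 155 (1985), 103--147.

\bibitem[OW]{OW} A. Ottazzi and B. Warhurst, \emph{Contact and $1$-quasiconformal maps on Carnot groups}, arXiv:1001.3817.

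\bibitem[Pa]{Pa} P. Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989), 1--60.

\bibitem[Re]{Re} Yu. G. Reshetnyak, \emph{Stability theorems in geometry and analysis}, Kluwer, 1994.

\bibitem[RS]{RS} L. P. Rothschild and E. M. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. 137 (1976), 247--320.

\bibitem[Si]{Si} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997), 391--407.

\bibitem[SS]{SS} B. Stovall and B. Street, \emph{Coordinates adapted to vector fields: canonical coordinates}, Geom. Funct. Anal. 28 (2018), 1780--1862.

\bibitem[YZZ]{YZZ} Z. Yan, H. Zhang and S. Zhang, \emph{The full isometry group of a sub-Riemannian manifold}, arXiv:2612.41773.

\end{thebibliography}

\end{document}
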